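# Reducibility for fast driven wave equations on tori: sharp estimates and the role of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the linear wave equation on $\mathbb T^d$ with a Sobolev smooth multiplicative potential, quasi-periodic in time with a frequency vector of length about $M$. For a potential of arbitrary size, the fraction of frequencies for which the equation is not reducible to a stable autonomous one is $O(M^{-1}\log M)$ if $d=1$ and $O((\log M)^{-1/2+\delta})$ if $d=2$. It can tend to $1$ if $d\ge3$. The first rate (with at least two frequencies) and the exponent $1/2$ are optimal. We also prove reducibility for small potentials in every dimension. For the Klein–Gordon equation with $d\geq3$, the critical amplitude is $M^{-1+o(1)}$.

## 1 Introduction

The subject of this paper is the equation
$$u_{tt}-\Delta u+q(x)u+v(\omega t,x)u=0,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d, \tag{1.1}$$
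under the assumptions
$$v\in H^S(\mathbb T^{\nu}\times\mathbb T^d,\mathbb R),\qquad \int_{\mathbb T^\nu}v(\varphi,x)\,d\varphi=0, \tag{V}$$
$$q\in C^\infty(\mathbb T^d,\mathbb R),\qquad \inf\operatorname{spec}(-\Delta+q)>0. \tag{Q}$$
The frequency ranges over $\mathcal R_M=\{\omega\in\mathbb R^\nu: M\le|\omega|\le2M\}$, where $M\ge1$. We write $\mathbb P$ for normalized Lebesgue outer measure on $\mathcal R_M$. We ask for which fraction of the frequencies (1.1) can be conjugated to a stable equation with constant coefficients.

For $d=1$, Franzoi [F] proved the following, extending work of Franzoi and Maspero [FM]. Fix $\alpha\in(0,1)$ and a small $\gamma>0$. For large $M$, equation (1.1) is reducible outside a fraction $O(\gamma)$ of the frequencies. The conjugation is $O(M^{-(1-\alpha)/2})$-close to the identity, and the $n$-th eigenvalue moves by $O(M^{-1}n^{-\alpha})$.

We improve these two bounds to $O(M^{-1})$ and $O(M^{-1}(M+n)^{-1})$. We also allow amplitudes proportional to $M$ and find the optimal measure estimate. We then show that reducibility by fast driving persists on $\mathbb T^2$ and fails on $\mathbb T^d$ for $d\ge3$.

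For small perturbations of the wave equation on the circle, see [SLX, BFPT]. On $\mathbb T^d$, Eliasson and Kuksin [EK] proved reducibility for the Schrödinger equation. For the wave equation with $d\geq2$ the usual second order Melnikov conditions fail. The closest results known to us are almost reducibility for small potentials [E2] and Montalto's theorem [Mo] for perturbations that are diagonal in space up to finite rank. Reducibility of the Klein–Gordon equation on $\mathbb T^d$ with a small multiplicative potential is stated as an open problem in [Mo]; see also [BB, BFPT]. Theorem 1.3 solves it.

### 1.1 Main results

If $d=1$ or $q$ is constant, put $\Lambda=\sqrt{-\Delta+q}$ and $W=v$. Otherwise put $\Lambda=\sqrt{1-\Delta}$ and $W=q-1+v$. In the variables $z_\pm=\Lambda^{1/2}u\pm i\Lambda^{-1/2}u_t$, equation (1.1) becomes
$$i\dot z=H(\omega t)z,\qquad H=J\Lambda+V,\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V=\tfrac12\Lambda^{-1/2}W\Lambda^{-1/2}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}, \tag{1.2}$$
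on $\mathcal H^r=H^r(\mathbb T^d,\mathbb C^2)$. Let $\mathcal C(z_+,z_-)=(\bar z_-,\bar z_+)$. An invertible operator $T$ is *symplectic* if $T^*JT=J$ and $\mathcal CT=T\mathcal C$.

For $d=1$, the eigenvalues of $\Lambda$ satisfy
$$\lambda_0<\lambda_{-1}\le\lambda_1<\lambda_{-2}\le\lambda_2<\dots,\qquad \lambda_j^2=j^2+O(1),$$
see [MW]. Let $E_n$ be the span of the eigenfunctions with indices $\pm n$.

Fix any $r_*\ge1$. We call $\omega$ *reducible* if there is a symplectic family $T(\varphi)$, $\varphi\in\mathbb T^\nu$, with two properties:

- $T^{\pm1}$ are bounded and strongly continuous in $\varphi$ on $\mathcal H^r$ for $|r|\le r_*$.
- The substitution $z=T(\omega t)y$ turns (1.2) into $i\dot y=H_\infty y$, where $H_\infty$ is time independent, self-adjoint and commutes with $J$. It preserves each $E_n\otimes\mathbb C^2$ if $d=1$, and it is a Fourier multiplier if $d\ge2$.

For such $\omega$, every solution in $\mathcal H^r$ is almost periodic, and $\|z(t)\|_{\mathcal H^r}\le C_\omega\|z(0)\|_{\mathcal H^r}$ for all $t$. Let $\mathcal N\subset\mathcal R_M$ be the set of frequencies that are not reducible. Put $\Gamma(\gamma)=\gamma\log(1/\gamma)$ if $\nu\ge2$, and $\Gamma(\gamma)=\gamma$ if $\nu=1$.

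**Theorem 1.1 (The circle).** *Let $d=1$. Assume (V), (Q) with $S=r_*+\sigma_*$, where $\sigma_*$ depends only on $\nu$. There are $c,C>0$, depending on $\nu,q,r_*$, with the following property. If*
$$M^{-1}\le\gamma\le\tfrac12,\qquad \varepsilon:=\frac{\|v\|_{H^S}}{\gamma M}\le c,$$
*then all $\omega$ outside a set of $\mathbb P$-measure at most $C\Gamma(\gamma)$ are reducible, and*
$$\sup_\varphi\|T(\varphi)^{\pm1}-\mathrm{Id}\|_{\mathcal L(\mathcal H^r)}\le C\varepsilon\quad(|r|\le r_*),\qquad |\lambda_j^\infty-\lambda_j|\le\frac{C\|v\|_{H^S}^2}{\gamma M(\gamma M+|j|)}.$$
*Here $\pm\lambda_j^\infty$ are the eigenvalues of $H_\infty$. They are Lipschitz in $\omega$.*

In particular, $\mathbb P(\mathcal N)=O(\Gamma(1/M))$ for fixed $v$.

**Theorem 1.2 (The two-dimensional torus).** *Let $d=2$ and $\delta\in(0,\frac12)$. There is $S=S(\nu,r_*,\delta)$ such that, for all $q,v$ satisfying (V), (Q), of any size,*
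$$\mathbb P(\mathcal N)\le C(\log M)^{-1/2+\delta}\qquad(M\ge2),$$
*with $C$ independent of $M$.*

**Theorem 1.3 (Small potentials in any dimension).** *Let $d\ge2$ and assume (Q). There are $k_*,S,c,C>0$ such that, for all $M\ge1$, $\eta\in(0,1]$ and all real $v$, of any average,*
$$\|v\|_{H^S}\le\eta M^{-k_*}\quad\Longrightarrow\quad\mathbb P(\mathcal N)\le C(\eta/M)^c .$$
*If $q$ is constant, one may take any $k_*>1$.*

Let $\mathcal U\subset\mathcal N$ be the set of frequencies for which (1.2) has an exponentially growing solution.

**Theorem 1.4 (Optimality).** *Let $q=1$ and let $M$ be large.*

1. *If $d=1$ and $v=\mathsf a\cos\varphi_1$ with $1\le \mathsf a\le cM$, then $\mathbb P(\mathcal U)\ge c\,\Gamma(\mathsf a/M)$.*
2. *If $d=2$ and $v=\cos\varphi_1$, then $\mathbb P(\mathcal U)\ge c(\log M)^{-1/2}$.*
3. *If $d\ge3$ and $v=8\cos\varphi_1$, then $\mathbb P(\mathcal U)\ge1-C/M$.*
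4. *If $d\ge3$ and $v=M^{-1}(\log M)\cos(\varphi_1+x_1)$, then $\mathbb P(\mathcal U)\ge c$.*

**Remark 1.5.** For $d\ge2$ we do not claim that $T$ is close to the identity, since it contains resonant rotations. We do not determine the best $k_*$ for nonconstant $q$. Nor do we study reduction to normal forms with hyperbolic directions.

### 1.2 Scheme of the proof

**The truncated Magnus normal form.** On the circle we apply the averaging step of [FM, F], which goes back to [ADHH], only to the modes $n\le\gamma M$. The new perturbation has size $\|v\|/(\gamma M+n)$. We impose Melnikov conditions with the same weight.

**The resonant normal form.** For $d\ge2$, a variant of the chain lemma of Bourgain [Bo, Lemma 20.14] and Berti–Bolle [BB] groups the resonant space-time Fourier sites into finite clusters. A normal form in the spirit of [BLM] decouples the clusters up to a smoothing remainder. Rotations of the kind introduced by Eliasson [E1] then make each cluster autonomous. On $\mathbb T^2$, stability of the clusters follows from a multiscale induction on the Krein signature. The induction starts because sums of two squares have density zero.

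**The KAM scheme and the Melnikov conditions.** A smoothing remainder allows Melnikov conditions that lose derivatives, as in [BBHM, Mo]. Our normal form is discontinuous in $\omega$, so we impose a condition on the original Floquet operator instead. It says that approximate Floquet solutions with nearly equal quasi-energies have nearly equal mean values of $-i\partial_\varphi$. Once these mean values are normalized to a unit cube, no small divisor with $\ell\neq0$ survives. Related quantities are used in physics to label Floquet states [LAT, SB].

## 2 Functional settings

Constants may depend on $\nu,d,q,r_*,\delta$, but not on $M,\gamma,\omega$. We write $\langle j\rangle=1+|j|$. If $\ell\in\mathbb Z^\nu\setminus\{0\}$ and $f$ is $\frac12$-Lipschitz on a subset of $\mathcal R_M$, integration along lines parallel to $\ell$ gives
$$\mathbb P\big(|\omega\cdot\ell+f(\omega)|\le t\big)\le \frac{Ct}{M|\ell|}. \tag{2.1}$$
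Hence the complement of
$$\Omega_0(\gamma)=\{\omega\in\mathcal R_M:|\omega\cdot\ell|\ge\gamma M|\ell|^{-\nu}\ \text{ for all }\ell\ne0\}$$
has measure at most $C\gamma$.

### 2.1 The Floquet operator

Let $D=-i\partial_\varphi$ and $K=\omega\cdot D+H$, acting on $L^2(\mathbb T^{\nu+d},\mathbb C^2)$ with normalized measure. The substitution $z=T(\omega t)y$ replaces $K$ by $T^{-1}KT$.

An operator $A$ is *Hamiltonian* if $JA$ is symmetric and $\mathcal CA=-A\mathcal C$. If $X(\varphi)$ is bounded and Hamiltonian, then $e^{iX}$ is symplectic, and $\operatorname{ad}_XA=i[A,X]$ preserves the Hamiltonian property. All our generators are bounded on $H^1(\mathbb T^{\nu+d})$ and have bounded commutator with the operator being conjugated. This justifies the Lie series below.

### 2.2 Matrix representation

**The case $d=1$.** Let $\kappa=\gamma M\ge1$ and $g_{nn'}=1+\max(n,n')/\kappa$. Let $A_{nn'}(\ell)$ be the block, from $E_{n'}\otimes\mathbb C^2$ to $E_n\otimes\mathbb C^2$, of the $\ell$-th Fourier coefficient of $A(\varphi)$. Put
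$$[A]_{k,s}=\sum_{\ell,h}(1+|\ell|+|h|)^s\sup_{n-n'=h}g_{nn'}^{-k}\|A_{nn'}(\ell)\|_{\rm HS},$$
$$[A]^{\rm Lip}_{k,s}=\sup_\omega[A(\omega)]_{k,s}+\sup_{\omega\ne\omega'}\frac{[A(\omega)-A(\omega')]_{k+1,s}}{|\omega-\omega'|}.$$
We use $\|R\|_s=[R]^{\rm Lip}_{-1,s}$ for remainders and $|X|_s=[X]^{\rm Lip}_{0,s+1}$ for generators. The projector $\Pi_N$ keeps the entries with $1+|\ell|+|n-n'|\le N$.

**The case $d\ge2$.** Here $\Lambda$ has eigenvalues $\lambda_j=\sqrt{|j|^2+m}$, for a constant $m>0$. A *mode* is a pair $a=(\sigma,j)\in\{\pm\}\times\mathbb Z^d$, and $e_a$ is $e^{ij\cdot x}$ placed in the component $\sigma$. A *site* $\alpha=(\ell,\sigma,j)$ labels the vector $e^{i\ell\cdot\varphi}e_a$. Put
$$|\alpha-\alpha'|=|\ell-\ell'|+|j-j'|,\qquad k_\alpha=\omega\cdot\ell+\sigma\lambda_j,\qquad K^0=\operatorname{diag}(k_\alpha),$$
so that $K=K^0+V$. An operator $A(\varphi)$ has matrix $A_{\alpha\alpha'}=A_{aa'}(\ell-\ell')$.

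Given a parameter $L\ge M$, let $w_j=L+|j|$. Let $\mathbf H^s$ be the $\ell^2$ space on the sites with weight $(|\ell|+w_j)^s$. Put
$$\|A\|_s=|A|_s=\sum_{\ell,a,a'}(|\ell|+w_j+w_{j'})^s|A_{aa'}(\ell)|.$$
Now $\Pi_N$ keeps the entries with $|\ell|+w_j+w_{j'}\le N$.

**Lemma 2.1.** *In both cases, deleting entries does not increase the norms, and for $s,t\geq0$*
$$\|XR\|_s+\|RX\|_s\le C_s(|X|_s\|R\|_0+|X|_0\|R\|_s),\qquad \|R-\Pi_NR\|_s\le N^{-t}\|R\|_{s+t}.$$
*Moreover $C_s|X|_s$ bounds the norm of $X(\varphi)$ on $\mathcal H^r$ for $|r|\le s$. It also bounds the norm of $X$ on $H^s(\mathbb T^{\nu+1})$ if $d=1$, and on $\mathbf H^s$ if $d\geq2$.*

*Proof.* This follows from the triangle inequality for the weights and Young's inequality. For $d=1$, use also $g_{nn''},g_{nn'}\le\langle n-n'\rangle g_{n'n''}$. The factor $\langle n-n'\rangle$ is absorbed by the extra derivative in $|X|_s$. ∎

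### 2.3 A measure estimate for indefinite pencils

**Lemma 2.2.** *Let $A,B$ be Hermitian $n\times n$ matrices. Let $I$ be the set of $t\in\mathbb R$ for which some unit vector $\Psi$ satisfies $\|(A+tB)\Psi\|\le\eta$ and $|\langle B\Psi,\Psi\rangle|\ge\beta$. Then*
$$|I|\le96\,n\|B\|^2\eta\beta^{-3}.$$

*Proof.* Let $e=4\eta\|B\|/\beta$, $f(y)=\sqrt{y^2+e^2}$ and $F(t)=\operatorname{tr}f(A+tB)$. Then $|F'|\le n\|B\|$. In an eigenbasis of $A+tB$, with eigenvalues $y_i$, the Daleckii–Krein formula [Bh, §V.3] gives
$$F''(t)=\sum_{i,k}\frac{f'(y_i)-f'(y_k)}{y_i-y_k}|B_{ik}|^2\ge\frac1{3e}\|\Pi B\Pi\|^2 .$$
Here $\Pi$ is the spectral projector on $[-e,e]$, and the quotient means $f''(y_i)$ when $y_i=y_k$.

For $t\in I$ we have $\|\Psi-\Pi\Psi\|\le\beta/(4\|B\|)$, so $\|\Pi B\Pi\|\ge\beta/2$. Therefore $|I|\beta^2/(12e)\le\int F''\le2n\|B\|$. ∎

Define vectors in $\mathbb R^\nu$ by
$$\mathfrak p(\psi)=\frac{\langle JD\psi,\psi\rangle}{\langle J\psi,\psi\rangle},\qquad \Theta(\psi,\psi')=\langle JD\psi,\psi\rangle\langle J\psi',\psi'\rangle-\langle J\psi,\psi\rangle\langle JD\psi',\psi'\rangle .$$

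**Corollary 2.3.** *Let $\mathcal B$ be a finite set of sites with $|\ell|\le N$, and let $K_{\mathcal B}$ be the compression of $K$ to $\mathcal B$. Outside a set of frequencies of measure at most*
$$C(\#\mathcal B)^2N^2\eta M^{-1}\beta^{-3},$$
*the following holds. If $\zeta\in\mathbb C$ and $\psi,\psi'$ are unit vectors on $\mathcal B$ with $\|(K_{\mathcal B}-\zeta)\psi\|\le\eta$ and $\|(K_{\mathcal B}-\zeta)\psi'\|\le\eta$, then $|\Theta(\psi,\psi')|<\beta$.*

*Proof.* The matrix $\mathcal A=JK_{\mathcal B}\otimes J-J\otimes JK_{\mathcal B}$ is Hermitian and affine in $\omega$, with $\|\partial_{\omega_i}\mathcal A\|\le2N$. For $\Psi=\psi\otimes\psi'$ we have $\|\mathcal A\Psi\|\le2\eta$ and $\langle\partial_{\omega_i}\mathcal A\,\Psi,\Psi\rangle=\Theta_i(\psi,\psi')$. Apply Lemma 2.2 on lines parallel to each axis. ∎

## 3 The truncated Magnus normal form

In this section $d=1$, and $\varepsilon\le1$ is as in Theorem 1.1. We first give a short proof of the localization estimate of [CW, F] in the form we need.

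**Lemma 3.1.** *One has*
$$\|V_{nn'}(\ell)\|_{\rm HS}\le \frac{C\|v\|_{H^S}}{(1+|\ell|+|n-n'|)^{S-2}\,(1+\max(n,n'))}.$$

*Proof.* Let $\psi\in E_n$ be a normalized eigenfunction of $\Lambda$ with eigenvalue $\lambda$, and put $h_n(k)=1+\big||k|-n\big|$. We have
$$(k^2-\lambda^2)\hat\psi=-\widehat{q\psi},\qquad h_n(k)\le C\langle k^2-\lambda^2\rangle,\qquad h_n(k)\le h_n(k')\langle k-k'\rangle.$$
Hence $\|h_n^{s+1}\hat\psi\|_{\ell^2}\le C_s\|h_n^s\hat\psi\|_{\ell^2}$. By induction, each of these norms is bounded uniformly in $n$.

Since $\langle n-n'\rangle\le h_n(k)\langle k-k'\rangle h_{n'}(k')$, Young's inequality bounds the blocks of $v$ by $C\|v\|_{H^S}(1+|\ell|+|n-n'|)^{1-S}$. Finally, $(\langle n\rangle\langle n'\rangle)^{-1/2}\le\langle n-n'\rangle/(1+\max(n,n'))$. ∎

**Theorem 3.2 (Truncated Magnus normal form).** *On $\Omega_0(\gamma)$ there is a Hamiltonian $Y$ such that*
$$e^{-iY}Ke^{iY}=\omega\cdot D+J\Lambda+R_0,\qquad |Y|_s+\|R_0\|_s\le C\varepsilon\quad(s\le S-3\nu-6).$$
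*The $\varphi$-average of $R_0$ has $\|\cdot\|_0$ norm at most $C\varepsilon^2$.*

*Proof.* Let $V'$ consist of the entries of $V$ with $n,n'\le\kappa$. Put $Y(\ell)=iV'(\ell)/(\omega\cdot\ell)$ for $\ell\ne0$, and $Y(0)=0$. Then $i[\omega\cdot D,Y]=-V'$.

As observed in [FM], the constant matrix in $V$ has square zero. Thus $e^{iY}=1+iY$ and
$$R_0=(V-V')+i[J\Lambda,Y]+YJ\Lambda Y .$$
On the entries of $V-V'$ we have $\kappa g_{nn'}\le2\max(n,n')$, so $\|V-V'\|_s\le C\varepsilon$.

On the entries of $Y$ we have $g_{nn'}\le2$. The function $(\omega\cdot\ell)^{-1}$ and its Lipschitz constant on $\Omega_0(\gamma)$ are at most $|\ell|^{2\nu+1}/\kappa$. Lemma 3.1 therefore gives
$$|Y|_s+\|\Lambda Y\|_s+\|Y\Lambda\|_s\le C\varepsilon.$$
By Lemma 2.1 the last term of $R_0$ is $O(\varepsilon^2)$. The other two have zero average. ∎

## 4 The resonant normal form

Let $d\ge2$. We treat three regimes together.

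- **(A)** $d=2$, $L=M$, $\varepsilon=1$, and (V) holds. Constants may depend on $\|v\|_{H^S}$. We take $\omega\in\Omega_0(\gamma)$ with $\gamma=(\log M)^{-1/2}$.
- **(B)** $q$ is constant and $\|v\|_{H^S}\le\varepsilon:=M^{-1}L^{-\delta}$.
- **(C)** $\varepsilon=1$ and $\|v\|_{H^S}\le L^{-k_*}$, where $k_*=2s_1+2d+1$.

We choose first a small $\theta>0$, then a large $s_1$, then a large $S$. These depend only on $\nu,d,r_*,\delta$. Finally we take $L$ large, and $o(1)$ refers to $L\to\infty$. In all regimes
$$|V_{\alpha\alpha'}|\le \frac{C\varepsilon}{\max(\langle j\rangle,\langle j'\rangle)}\,(1+|\alpha-\alpha'|)^{1-S}. \tag{4.1}$$

**Theorem 4.1 (Resonant normal form).** *Exclude a suitable set of frequencies, of measure at most $C(\log M)^{-1/2+\delta}$ in (A) and at most $CL^{-c}$ in (B), (C). Then there is a symplectic family $T_0$, with $T_0^{\pm1}$ bounded and strongly continuous on every $\mathcal H^r$, such that*
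$$T_0^{-1}KT_0=\omega\cdot D+\operatorname{diag}(\mu_a)+R_0,\qquad \mu_a\in\mathbb R,$$
$$\|R_0\|_{s_1-1}\le C,\qquad\|T_0\|_{\mathcal L(\mathbf H^s)}\le C_sL^{1/2}.$$
*Put $\mathfrak p_a=\mathfrak p(T_0e_a)$. There are a cube $\mathcal Q=(t,t+1)^\nu$ and a constant $C_3$ such that, for all $a=(\sigma,j)$:*

1. *$\sigma\mathfrak p_a$ lies in $\mathcal Q$, at distance at least $w_j^{-d-1}$ from its boundary;*
2. *$\sigma(\mu_a-\omega\cdot\mathfrak p_a)\ge c$;*
3. *$cw_j\le\sigma\mu_a+C_3L\le Cw_j$.*

Since all weights are at least $L$, the remainder $R_0$ is very small in lower norms.

### 4.1 Clusters

Put $\rho=L^\theta$ and $\rho_j=w_j^\theta$. We impose
$$|P(\omega)|\ge\rho^{-1}|P|^{-\tau_D}\quad\text{for all nonzero integer polynomials }P\text{ of degree}\le2. \tag{D}$$
Here $|P|$ is the largest modulus of a coefficient and $\tau_D=(\nu+1)(\nu+2)+2$. The polynomial $P(M\,\cdot)$ has a coefficient of modulus at least $1$, so $\mathbb P(|P(\omega)|\le t)\le C\sqrt t$. Summing over $P$, condition (D) excludes measure at most $C\rho^{-1/2}$.

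Two sites with $|j|\ge|j'|$ are *linked* if
$$|\alpha-\alpha'|\le\rho_j,\qquad |k_\alpha-k_{\alpha'}|\le\varepsilon\rho_j/\langle j\rangle .$$
In regime (C) we also require $|j|\ge L^2$ when $\ell\ne\ell'$.

*Clusters* are the connected components of this graph. They are permuted by translations in $\ell$ and by $\mathcal C$, which sends $\alpha$ to $-\alpha$. With $C_1$ from Lemma A.1, put $C_2=(C_1+2)(\tau_D+2)$ and $r_0=\rho^{2C_2}$. A cluster is *high* if it contains a site with $|j|\ge r_0$, and *low* otherwise. It is *mixed* if it contains both signs.

**Lemma 4.2.** *After excluding measure at most $CL^{-\delta/2}$ in regime (B), the following hold.*

1. *The cluster of a site with $|j|\ge r_0$ has diameter at most $\min(\rho_j^{C_2},|j|/2)$, and its sites have distinct modes.*
2. *On each low cluster $\ell$ is constant.*
3. *Mixed high clusters occur only in (A). Each contains a site with $M^{1/2}\le|j|\le M^{3/2}$.*

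*Proof.* (1) Let $r=|j|$ and $B=4\rho_j$. For small $\theta$ we have $r\ge B^{C_2}$. Consider a path of distinct linked sites from the given site, with at most $\lceil B^{C_1}\rceil$ steps. It stays in $r/2\le|j'|\le2r$. Each step has length at most $B$ and changes $k_\alpha$ by at most $B/r$.

Two of its sites with the same mode would satisfy
$$0<|\ell-\ell'|\le4B^{C_1+1},\qquad|\omega\cdot(\ell-\ell')|\le4B^{C_1+1}/r,$$
contrary to (D). So Lemma A.1 applies, and the path has fewer than $B^{C_1}$ steps. This bounds the diameter. The same use of (D) now applies to any two sites of the cluster.

(2), (3) A link between opposite signs has $|j|\le3M\rho_j$. Hence it has $|j|\le L^{3/2}$ and $|j|\le Mr_0$. If also $\ell=\ell'$, then $|j|\le C\rho$, so the link belongs to a low cluster. It remains to study links with $\ell\ne\ell'$.

In (C) they have $|j|\ge L^2$ by definition. In (A) they have $|j|\ge M^{1/2}$. Indeed, otherwise $|\omega\cdot(\ell-\ell')|\le CM^{1/2}$ with $|\ell-\ell'|\le2\rho$, contradicting $\omega\in\Omega_0(\gamma)$.

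In (B) we remove all $\omega$ having such a link with $|j|\le Mr_0$. In this range $\rho_j\le2\rho^2$. For $r\le\langle j\rangle\le2r$, the pair $(\lambda_j,\lambda_{j'})$ is determined by the integers $|j|^2\le4r^2$ and $|j|^2-|j'|^2\in[0,Cr\rho^2]$. By (2.1), the removed measure is at most
$$C\sum_{r\le 2Mr_0\ \rm dyadic}\rho^{2\nu}\cdot r^3\rho^2\cdot\frac{\varepsilon\rho^2}{rM}\le C\varepsilon M\rho^{2\nu+4}r_0^2\le CL^{-\delta/2}.\qquad∎$$

For small $\theta$, the weights $w_j$ are therefore comparable on each cluster, and a cluster has at most $w_j^{1/2}$ sites. A mixed cluster has at most $L$ sites.

### 4.2 Reduction to a smoothing remainder

Let $\vartheta=\theta/(2(\nu+d+2))$. An operator is *local* if $A_{\alpha\alpha'}=0$ for $|\alpha-\alpha'|>Cw_j^\vartheta$, with $C$ independent of $L$. Write $A^{\rm cl}$ for the part of $A$ whose entries join sites of the same cluster.

**Lemma 4.3.** *There is a product $\Phi$ of boundedly many factors $e^{iX}$ such that*
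$$\Phi^{-1}K\Phi=K^0+Z+R,\qquad Z=Z^{\rm cl},\qquad\|Z-V^{\rm cl}\|_{\mathcal L(L^2)}=o(1),\qquad\|R\|_{s_1}\le C.$$
*The operators $Z,R,X$ are Hamiltonian. Each $X$ is local, with absolute row and column sums at most $CL^{-\theta/2}$.*

*Proof.* Let $\mathcal O(t)$ be the class of local operators with $|A_{\alpha\alpha'}|\le C\varepsilon w_j^{-t}/\langle j\rangle$. A local operator has at most $Cw_j^{\vartheta(\nu+d)}$ entries in each row and column. On these entries $w_j\asymp w_{j'}$ and $\langle j\rangle/\langle j'\rangle\le Cw_j^\vartheta$. In particular, elements of $\mathcal O(s_1+d+2)$ have bounded $\|\cdot\|_{s_1}$ norm.

Put into $R$ the entries of $V$ with $|\alpha-\alpha'|>\max(w_j,w_{j'})^\vartheta$. By (4.1) their $\|\cdot\|_{s_1}$ norm is bounded once $\vartheta(S-1)>s_1+\nu+2d$. In (C), also put into $R$ the remaining entries with $\ell\ne\ell'$ and $|j|,|j'|\le2L^2$. These come from $v$ alone, and their norm is at most $CL^{2s_1+2d+1}\|v\|_{H^S}\le C$.

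We now have an operator $K^0+Z+F+R$ with
$$Z=Z^{\rm cl}\in\mathcal O(0),\qquad F\in\mathcal O(t),\qquad F^{\rm cl}=0,$$
for $t=0$. Given such an operator, set $X_{\alpha\alpha'}=iF_{\alpha\alpha'}/(k_\alpha-k_{\alpha'})$ on the nonzero entries of $F$, and zero elsewhere. These pairs are not linked, so
$$|X_{\alpha\alpha'}|\le Cw_j^{-t-\theta+\vartheta}.$$
In (C) we use here that all entries with $\ell\ne\ell'$ have $|j|\ge2L^2-CL^{2\vartheta}$. This persists under finitely many products of local operators.

The bound on the row and column sums follows. Moreover $\operatorname{ad}_X$ maps $\mathcal O(t')$ into $\mathcal O(t'+t+\theta/2)$, and left and right multiplication by $X$ are bounded for $\|\cdot\|_{s_1}$. Since $\operatorname{ad}_XK^0=-F$, conjugation by $e^{iX}$ gives
$$K^0+Z+\sum_{k\ge1}\frac1{k!}\operatorname{ad}_X^k\Big(Z+\frac{k}{k+1}F\Big)+e^{-iX}Re^{iX}.$$
The terms with $k\theta/2\ge s_1+d+2$ sum to an operator of bounded $\|\cdot\|_{s_1}$ norm, which we put into $R$. The others lie in $\mathcal O(t+\theta/2)$. We add their cluster part to $Z$ and call the rest $F$.

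After boundedly many steps $F$ can be put into $R$. The total change of $Z$ lies in $\mathcal O(\theta/2)$, so it has operator norm $o(1)$. ∎

By Schur's test, each $X$ has norm at most $C_sL^{-\theta/2}$ on $\mathbf H^s$. Thus $\Phi=1+o(1)$ on $\mathbf H^s$. Likewise $\Phi^{\pm1}$ is bounded and strongly continuous on every $\mathcal H^r$.

### 4.3 The Krein signature on $\mathbb T^2$

This subsection concerns regime (A). Put
$$\delta_1=\frac{\delta}{\nu+2},\qquad \tau_3=10\nu+14+\frac2{\delta_1},\qquad n_0=(\log M)^{\delta_1}.$$
The *scales* are the numbers $n_0^{2^k}$, $k\geq0$, not exceeding $M^{1/(20(\nu+1))}$.

An *$n$-quasimode* is a unit vector $\psi$ supported in a ball $\{|\alpha-\alpha_0|\le n\}$ such that, for some $\zeta\in\mathbb C$,
$$r:=|j_0|\ge M^{1/3}+2n,\qquad\|(K-\zeta)\psi\|\le n^{-\tau_3}/r .$$

We use Landau's theorem [La]: the number of sums of two squares up to $X$ is asymptotic to a positive constant times $X/\sqrt{\log X}$.

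**Proposition 4.4.** *Outside a set of measure at most $C(\log M)^{-1/2+\delta}$, every $n$-quasimode, at every scale $n$, satisfies $|\langle J\psi,\psi\rangle|\ge\frac12+\frac1n$.*

*Proof.* **Step I: singular sites.** Let $\psi$ be an $n$-quasimode and let $s=2\tau_3$. By (4.1), the matrix $r|V_{\alpha\alpha'}|(1+|\alpha-\alpha'|)^s$, with $\alpha'$ in the ball, has norm at most a constant $C_V$. Let $A=10(C_V+1)$. Call a site of the ball *singular* if $|k_\alpha-\zeta|\le A/r$, and *regular* otherwise.

Let $\mathsf d(\alpha)$ be the distance to the singular sites. For $t\geq0$ put $h=(1+\min(\mathsf d,t))^s$. Dividing the equation for $\psi$ by $k_\alpha-\zeta$ on the regular sites gives
$$\|h\psi1_{\rm reg}\|\le A^{-1}\big(C_V\|h\psi\|+(1+t)^sn^{-\tau_3}\big).$$
Since $h=1$ on the singular sites, we obtain
$$\|\psi1_{\rm reg}\|\le\tfrac1{10},\qquad\|\psi1_{\mathsf d\ge t}\|\le2(t^{-s}+n^{-\tau_3}). \tag{4.2}$$
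In particular, $|\langle J\psi,\psi\rangle|\ge0.98$ if all singular sites have the same sign.

There are at most $C_0$ singular sites, with $C_0$ independent of $n$ and $M$. To see this, take two of the same sign. They satisfy $|\omega\cdot(\ell-\ell')|\le2n+1$, so $\ell=\ell'$. Then $\big||j|^2-|j'|^2\big|\le C$, and hence $|j\cdot(j'-j)|\le Cn^2$.

Three such points that are not collinear would give $r\le Cn^3$ by Cramer's rule, which is false. So the singular sites of one sign lie on a lattice line. Along that line $|j|^2$ is a quadratic polynomial with leading coefficient at least $1$. It lies in an interval of length $C$ only boundedly many times.

If singular sites of both signs occur, then
$$\big||\omega\cdot\ell|-\lambda_j-\lambda_{j'}\big|\le2A/r \tag{4.3}$$
for some $0<|\ell|\le2n$ and $j,j'$ in the ball. In that case
$$c\gamma Mn^{-\nu}\le r\le CMn. \tag{4.4}$$

**Step II: the first scale.** We have
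$$(\lambda_j+\lambda_{j'})^2=|j+j'|^2+|j-j'|^2+4m-(\lambda_j-\lambda_{j'})^2=|j+j'|^2+O(n^2).$$
So (4.3) implies $\big||\omega\cdot\ell|-\sqrt y\big|\le Cn^2/\sqrt y$ for some sum of two squares $1\le y\le CM^2|\ell|^2$. By (2.1), Landau's theorem and partial summation, this happens at $n=n_0$ on a set of measure at most
$$\sum_{0<|\ell|\le2n_0}\ \sum_y\frac{Cn_0^2}{M|\ell|\sqrt y}\le\frac{Cn_0^{\nu+2}}{\sqrt{\log M}}=C(\log M)^{-1/2+\delta}.$$
Outside this set the claim holds at the scale $n_0$.

**Step III: from $n$ to $n^2$.** Let $\psi$ be an $n^2$-quasimode. After translating in $\ell$, its ball $\mathcal B$ has $\ell_0=0$. We may assume that both signs occur among the singular sites, so (4.4) holds with $n^2$ in place of $n$.

Let $t=n/(10C_0)$. Group the singular sites by joining those at distance at most $4t$. The $2t$-neighbourhoods of the groups are disjoint, and each lies in a ball of radius $n$ centred in $\mathcal B$. Let $\chi_i$ be their indicator functions and put $\psi_i=\chi_i\psi$.

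By (4.2), $\|\psi1_{\mathsf d\ge t}\|\le Cn^{-2\tau_3}$. On $\psi1_{\mathsf d<t}$, the commutator $[V,\chi_i]$ involves only entries with $|\alpha-\alpha'|\ge t$. Therefore
$$\Big\|\psi-\sum_i\psi_i\Big\|\le Cn^{-2\tau_3},\qquad\|(K-\zeta)\psi_i\|\le Cn^{-2\tau_3}/r .$$
Each $\psi_i$ of norm at least $1/n$ is thus a multiple of an $n$-quasimode. If $\langle J\psi_i,\psi_i\rangle$ has the same sign for all of these, the induction hypothesis gives
$$|\langle J\psi,\psi\rangle|\ge\tfrac12+\tfrac1n-Cn^{-2}\ge\tfrac12+n^{-2}.$$

Otherwise two normalized pieces satisfy $\langle J\phi,\phi\rangle\ge\frac12$ and $\langle J\phi',\phi'\rangle\le-\frac12$. We have $JH\ge r/3$ on $\mathcal B$. Writing $\omega\cdot D=(K-\zeta)+\zeta-H$, we get
$$\omega\cdot\Theta(\phi,\phi')=\langle J\phi,\phi\rangle\langle JH\phi',\phi'\rangle-\langle JH\phi,\phi\rangle\langle J\phi',\phi'\rangle+O(1)\ge r/4 .$$
By (4.4), $|\Theta(\phi,\phi')|\ge c\gamma n^{-2\nu}$.

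Apply Corollary 2.3 with $\#\mathcal B\le Cn^{2\nu+4}$, $N=n^2$ and $\eta=n^{-\tau_3}/r$. Summing over the centres, this alternative occurs on a set of measure at most
$$\sum_{0<|j_0|\le CMn^2}\frac{C\gamma^{-3}n^{10\nu+12-\tau_3}}{M|j_0|}\le C\gamma^{-3}n^{-2/\delta_1}.$$
The sum over all scales is at most $C\gamma$. ∎

### 4.4 Proof of Theorem 4.1

**Step I: the eigenvectors are definite.** Take a cluster, translated so that it contains a site with $\ell=0$. Let $f$ be a unit eigenvector of $K^0+Z$ on it, with eigenvalue $\mu\in\mathbb C$. We claim that
$$|\langle Jf,f\rangle|\ge c. \tag{4.5}$$
This is clear if the cluster is not mixed.

Let $H_{\rm av}$ be the $\varphi$-average of $H$. The form $JH_{\rm av}$ is the energy of the averaged wave equation. The average of $v$ is zero or $o(1)$, so (Q) gives $JH_{\rm av}\ge c\Lambda$. On a low cluster, $K^0+Z$ equals the compression of $H_{\rm av}$ up to $o(1)$. Hence
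$$\mu\langle Jf,f\rangle\ge c\langle\Lambda f,f\rangle,\qquad|\mu|\le C\langle\Lambda f,f\rangle,$$
and (4.5) follows.

For a mixed high cluster, truncate the exponential series in $\Phi$ at a large fixed order. This gives a local $\tilde\Phi$ with $\|\Phi-\tilde\Phi\|_{\mathcal L(\mathbf H^1)}\le M^{-s_1}$. Since $|\mu|$ and $\|f\|_{\mathbf H^1}$ are at most $CM^{3/2}$, we have
$$\|(K-\mu)\tilde\Phi f\|\le CM^{3-s_1}.$$
Take $\theta$ small and $s_1\ge\tau_3+5$. By Lemma 4.2, the vector $\tilde\Phi f=f+o(1)$ is then a multiple of a quasimode at the largest scale. Proposition 4.4 gives (4.5).

**Step II: diagonalization of the clusters.** By (4.5), $\mu$ is real, and the $J$-orthogonal complement of $f$ is invariant and nondegenerate. By induction, each cluster has a $J$-orthonormal eigenbasis. By Sylvester's law we can label it by the modes of the cluster, so that
$$(K^0+Z)f_a=\mu_af_a,\qquad\langle Jf_a,f_a\rangle=\sigma,\qquad1\le\|f_a\|\le C.$$
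We do this for one cluster in each translation class. The corresponding sets of modes partition $\{\pm\}\times\mathbb Z^d$.

We can arrange $f_{-a}=\mathcal Cf_a$. For two distinct conjugate classes, use this as the definition on one of them. A self-conjugate class is low, by Lemma 4.2(1). There the sign of $\langle Jf,f\rangle$ is the sign of $\mu$, and $\mathcal C$ reverses both. So we choose the positive vectors and conjugate them.

The sites of a cluster have distinct modes. Hence, for each fixed $\varphi$, the vectors $f_a(\varphi)$ are still $J$-orthonormal. The operator defined by $G(\varphi)e_a=f_a(\varphi)$ is therefore symplectic, and
$$G^{-1}(K^0+Z)G=\omega\cdot D+\operatorname{diag}(\mu_a).$$

**Step III: normalization.** Let $\psi_a=\Phi f_a$. Then $\|\psi_a\|_{\mathbf H^1}\le Cw_j$, so $|\mathfrak p(\psi_a)|\le Cw_j$.

Since $\sum_jw_j^{-d-1}\le C/L$, there is $t\in[0,1]$ with the following property. For all $a$ with $\sigma=+$, each coordinate of $\mathfrak p(\psi_a)$ is at distance at least $w_j^{-d-1}$ from $t+\mathbb Z$.

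Multiplying $f_a$ by $e^{i\ell\cdot\varphi}$ adds $\ell$ to $\mathfrak p(\psi_a)$ and $\omega\cdot\ell$ to $\mu_a$. We choose these factors to obtain (1), keeping $f_{-a}=\mathcal Cf_a$. With the resulting $G$, set $T_0=\Phi G$ and $R_0=G^{-1}RG$.

We have $G=G_1UG_2$. The $G_i$ are diagonal, with entries $e^{i\ell(a)\cdot\varphi}$ and $|\ell(a)|\le Cw_j$. They change the weights of $\mathbf H^s$ and of $\|\cdot\|_s$ by bounded factors. The matrix $U$ is constant and block diagonal, with bounded entries and blocks of dimension at most $w_j^{1/2}$. Its unmixed blocks are unitary, and its mixed blocks have norm at most $CL^{1/2}$. As $G^{-1}=JG^*J$, the assertions on $T_0$ and $R_0$ follow.

**Step IV: the mean energy.** Pairing $(K-\mu_a)\psi_a=\Phi Rf_a$ with $J\psi_a$ gives
$$\sigma(\mu_a-\omega\cdot\mathfrak p_a)=\langle JH\psi_a,\psi_a\rangle+o(1).$$
The right side is at most $Cw_j$. For a high cluster it is at least $c|j|$, because $\psi_a=f_a+o(1)$ and $JH-\Lambda$ is bounded.

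For a low cluster it is at least $c$. Indeed $JH_{\rm av}\ge c$, the operator $H-H_{\rm av}$ is bounded, and $\langle J(H-H_{\rm av})f_a,f_a\rangle=0$ by Lemma 4.2(2).

This proves (2). It also proves (3), since $|\omega\cdot\mathfrak p_a|\le CL$ and $r_0\le L$. ∎

## 5 The KAM reducibility transformation

### 5.1 The iterative lemma

Suppose that $\mathcal H^0$ is split orthogonally into finite-dimensional *blocks*, on each of which $J=\pm1$, and which are permuted by $\mathcal C$. Let $R^{\rm d}$ be the block-diagonal part of the $\varphi$-average of $R$.

Let $N_p=N_0^{(3/2)^p}$. Consider $K_p=\omega\cdot D+A_p+R_p$, where $A_p,R_p$ are Hamiltonian and $A_p=A_p^{\rm d}$. Then $A_p$ is self-adjoint. The homological equation is
$$i[\omega\cdot D+A_p,X_p]=-F_p,\qquad F_p=\Pi_{N_p}(R_p-R_p^{\rm d}). \tag{5.1}$$
On the $\ell$-th Fourier coefficient between two blocks, the commutator acts as a self-adjoint map for the Hilbert–Schmidt product. Its eigenvalues are the *divisors* $\omega\cdot\ell+\mu-\mu'$, where $\mu,\mu'$ are eigenvalues of $A_p$ on the two blocks. We set $X_p=0$ on the pairs of blocks and harmonics where $F_p$ vanishes. If the remaining divisors are nonzero, the solution is unique and hence Hamiltonian.

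Fix $\tau\geq1$. We call step $p$ *solvable* if $|X_p|_s\le C_sN_p^\tau\|R_p\|_s$, with constants independent of $p$ and $N_0$. We then put $K_{p+1}=e^{-iX_p}K_pe^{iX_p}$ and $A_{p+1}=A_p+R_p^{\rm d}$.

**Lemma 5.1 (Iterative lemma).** *Let $b=3\tau+3$, let $N_0$ be large, and assume $\|R_0\|_{2b}\le N_0^{-b}$. If the steps before $p$ are solvable, then $\|R_p\|_0\le N_p^{-b}$ and*
$$\sum_{i\le p}N_i^\tau\|R_i\|_s\le C_sN_0^\tau\|R_0\|_{s+2b},\qquad\sum_{1\le i\le p}\|R_i^{\rm d}\|_0\le CN_0^\tau\|R_0\|_{2b}^2 .$$

*Proof.* The Lie series gives $R_{i+1}=(1-\Pi_{N_i})(R_i-R_i^{\rm d})+Q_i$, where
$$Q_i=\sum_{k\ge1}\frac1{k!}\operatorname{ad}_{X_i}^k\Big(R_i-\frac{F_i}{k+1}\Big).$$
Assume $\|R_i\|_0\le N_i^{-b}$ up to the current step. Lemma 2.1 gives $\|Q_i\|_s\le C_sN_i^\tau\|R_i\|_0\|R_i\|_s$. Thus $\|R_{i+1}\|_s\le(1+C_sN_i^{\tau-b})\|R_i\|_s$, and so $\|R_{i+1}\|_s\le C_s\|R_0\|_s$. It follows that
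$$\|R_{i+1}\|_0\le CN_i^{-2b}+CN_i^{\tau-2b}\le N_{i+1}^{-b},$$
$$\|R_{i+1}\|_s\le C_s(N_i^{-2b}+N_i^{\tau-b})\|R_0\|_{s+2b}\le C_sN_{i+1}^{-\tau-2}\|R_0\|_{s+2b}.$$
These close the induction and give the first sum. The second sum follows from $R_{i+1}^{\rm d}=Q_i^{\rm d}$. ∎

Suppose that all steps are solvable and $\|R_0\|_{r_*+2b}<\infty$. Then $\sum|X_p|_{r_*}<\infty$. So $e^{iX_0}e^{iX_1}\cdots$ and its inverse converge on $\mathcal H^r$ for $|r|\le r_*$, uniformly in $\varphi$. Their first $\varphi$-derivatives converge on $\mathcal H^0$. The limit conjugates $K_0$ to $\omega\cdot D+A_\infty$, with $A_\infty$ block diagonal and self-adjoint.

### 5.2 Melnikov conditions on the circle and proof of Theorem 1.1

Start from Theorem 3.2, with $A_0=J\Lambda$. The blocks are the two copies of each $E_n$. Put
$$\tau_0=\nu+3,\qquad\tau=2\tau_0+2,\qquad\sigma_*=2b+3\nu+6.$$
Fix $N_0$ large and then take $\varepsilon$ small. At step $p$ the norms are taken over a set $\Omega_p$, starting from $\Omega_0=\Omega_0(\gamma)$.

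The eigenvalues of $A_p$ on the block $(\sigma,n)$ are $\sigma\mu_j$, $j=\pm n$, with $\mu_{-n}\le\mu_n$. Lemma 5.1 and Theorem 3.2 give $\|A_p-A_0\|_0\le C\varepsilon^2$. By Weyl's inequality,
$$|\mu_j-\lambda_j|\le C\varepsilon^2/g_{nn},\qquad\operatorname{Lip}\mu_j\le C\varepsilon^2\le\tfrac14. \tag{5.2}$$

Write $N=N_p$. Let $\Omega_{p+1}$ be the set of $\omega\in\Omega_p$ such that
$$|\omega\cdot\ell+\sigma\mu_j-\sigma'\mu_{j'}|\ge N^{-\tau_0}/g_{nn'} \tag{5.3}$$
whenever $|\ell|+|n-n'|\le N$ and $(\ell,\sigma,n)\ne(0,\sigma',n')$.

On this set the inverse in (5.1) has norm at most $N^{\tau_0}g_{nn'}$. By the resolvent identity, its Lipschitz constant is at most $CN^{2\tau_0+1}g_{nn'}^2$. The norms of Section 2.2 allow exactly these powers of $g_{nn'}$, so the step is solvable.

For $\ell=0$, condition (5.3) holds automatically, because distinct blocks have uniformly separated spectra. Now fix $\ell\ne0$, the signs and $n-n'$, and let $\bar n=\max(n,n')$. By (2.1), each inequality (5.3) removes measure at most $C\gamma N^{-\tau_0}/(\kappa+\bar n)$.

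- Suppose $\sigma=\sigma'$. The indices with $\bar n\le2\kappa N^{\tau_0}$ remove at most $C\gamma N^{-\tau_0}\log N$. For larger $\bar n$, (5.2) places all the removed sets in the single slab $|\omega\cdot\ell+\sigma(n-n')|\le CN^{-\tau_0}$. Its measure is at most $CN^{-\tau_0}/M\le C\gamma N^{-\tau_0}$.
- Suppose $\sigma\ne\sigma'$. Then (5.3) can fail only if $\bar n\le CMN$, so the removed measure is at most $C\gamma N^{-\tau_0}\log(N/\gamma)$. If $\nu=1$, failure also requires $1+\bar n\ge cM$, and the logarithm becomes $\log N$.

There are $O(N^{\nu+1})$ choices of $\ell$ and $n-n'$. Summing over $p$, the complement of $\bigcap\Omega_p$ has measure at most $C\Gamma(\gamma)$.

On $\bigcap\Omega_p$ take $T=e^{iY}e^{iX_0}e^{iX_1}\cdots$. We have $|Y|_{r_*}+\sum|X_p|_{r_*}\le C\varepsilon$, which gives the bound on $T^{\pm1}$. The assertions on the eigenvalues are the limit of (5.2). ∎

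### 5.3 Melnikov conditions for $d\ge2$

Start from Theorem 4.1, with $A_0=\operatorname{diag}(\mu_a)$. Put
$$\tau_1=2\nu+5d+16,\qquad\tau_2=2\tau_1+1,\qquad\tau=\tau_2+d,\qquad s_2=\tau_2+4+r_*.$$
Take $s_1\ge s_2+3b+2$ and $N_0=L$. Then $\|R_0\|_{s_2+2b}\le CL^{-b-1}$, so Lemma 5.1 applies. Put $T_p=T_0e^{iX_0}\cdots e^{iX_{p-1}}$. As long as the iteration proceeds,
$$\sum_{i\le p}\|R_i\|_{s_2}\le1,\qquad\|T_p\|_{\mathcal L(\mathbf H^s)}\le CL^{1/2}\quad(s\le s_2). \tag{5.4}$$

**The blocks.** By Theorem 4.1(3), at most $C2^{kd}$ of the numbers $\sigma\mu_a+C_3L$ are below $2^{k+2}$. For each $k\geq0$, choose $t_k\in[2^k,2^{k+1}]$ at distance at least $c2^{k(1-d)}$ from all these numbers. A block is spanned by the $e_a$ of one sign with
$$t_k<\sigma\mu_a+C_3L<t_{k+1}.$$
On such a block $w_j\asymp2^k$, and its dimension is at most $C2^{kd}$. By (5.4), $A_p-A_0$ and $R_p$ have norm at most $C2^{-ks_2}$ on it.

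**The excluded frequencies.** For each integer $N\ge L$, remove the set given by Corollary 2.3 with
$$\mathcal B_N=\{|\ell|+|j|\le N\},\qquad\eta=N^{-\tau_1},\qquad\beta=N^{-d-4}.$$
The total measure is at most $C\sum_{N\ge L}N^{-2}\le C/L$. No further frequencies will be removed.

A *state of size at most $n$* is a vector $\psi=T_pe^{i\ell\cdot\varphi}f$, where $f$ is a unit eigenvector of $A_p$ in a block on which $|\ell|+w_j\le n$. If $A_pf=\mu f$, its *quasi-energy* is $\zeta=\omega\cdot\ell+\mu$ and its *error* is $\|R_pf\|$. Note that $n\ge L$, that $\langle J\psi,\psi\rangle$ is the sign of the block, and that $\mathfrak p(\psi)=\ell+\mathfrak p(T_pf)$.

**Lemma 5.2.** *Let $\psi,\psi'$ be states of size at most $n$, possibly from different steps. If their errors and $|\zeta-\zeta'|$ are at most $n^{-\tau_2}$, then*
$$|\mathfrak p(\psi)-\mathfrak p(\psi')|\le n^{-d-2}.$$

*Proof.* Let $N=\lceil n^2\rceil$ and let $P$ be the projector on $\mathcal B_N$. By (5.4), $\|\psi\|_{\mathbf H^s}\le Cn^{s+1/2}$ for $s\le s_2$. Hence
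$$\|\psi-P\psi\|_{\mathbf H^1}\le Cn^{3-s_2}\le n^{-\tau_2}.$$
In particular $\frac12\le\|P\psi\|\le Cn^{1/2}$. Also
$$(K_{\mathcal B_N}-\zeta)P\psi=P(K-\zeta)\psi-PV(1-P)\psi$$
has norm at most $Cn^{1/2-\tau_2}\le\frac12N^{-\tau_1}$. The same bounds hold for $\psi'$, with the same $\zeta$.

Corollary 2.3 gives $|\Theta(P\psi,P\psi')|\le Cn^2N^{-d-4}$. Since $P$ commutes with $J$ and $D$, removing $P$ changes $\Theta$ by at most $Cn^{2-2\tau_2}$. Finally, $|\Theta(\psi,\psi')|=|\mathfrak p(\psi)-\mathfrak p(\psi')|$. ∎

**Lemma 5.3.** *Every step is solvable.*

*Proof.* Suppose that step $p$ has been reached. Let $f$ be a unit eigenvector of $A_p$, with eigenvalue $\mu$, in a block of sign $\sigma$. Let $n_f$ be the largest weight on that block.

By Weyl's inequality, $|\mu-\mu_a|\le Cn_f^{-s_2}$ for some mode $a$ of the block. Lemma 5.2, applied to $T_pf$ and $T_0e_a$, gives $|\mathfrak p(T_pf)-\mathfrak p_a|\le n_f^{-d-2}$. Write $\mathfrak p=\mathfrak p(T_pf)$. Since $|\omega|\le2n_f$, Theorem 4.1 yields
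$$\sigma\mathfrak p\in\mathcal Q,\qquad\operatorname{dist}(\sigma\mathfrak p,\partial\mathcal Q)\ge\tfrac12n_f^{-d-1},\qquad\sigma(\mu-\omega\cdot\mathfrak p)\ge c/2. \tag{5.5}$$

Consider a divisor $\omega\cdot\ell+\mu-\mu'$ needed in (5.1), with eigenvectors $f,f'$. The states $T_pe^{i\ell\cdot\varphi}f$ and $T_pf'$ have size at most $n=CN_p$. Their errors are at most $N_p^{-b}\le n^{-\tau_2}$.

Suppose that the divisor has modulus at most $n^{-\tau_2}$. Lemma 5.2 gives
$$|\ell+\mathfrak p-\mathfrak p'|\le n^{-d-2}.$$
So $\mu-\omega\cdot\mathfrak p$ and $\mu'-\omega\cdot\mathfrak p'$ differ by $o(1)$, and (5.5) forces $\sigma=\sigma'$. Thus $\mathfrak p$ and $\mathfrak p'$ lie in the same unit cube. Each coordinate of $\mathfrak p-\mathfrak p'$ then has modulus at most $1-n^{-d-1}$, so $\ell=0$.

The spectra of two distinct blocks of the same sign and of size at most $n$ are at distance at least $cn^{1-d}$. The two blocks therefore coincide. But these entries were removed with $R_p^{\rm d}$, a contradiction.

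Hence all needed divisors have modulus at least $cN_p^{-\tau_2}$. Passing from Hilbert–Schmidt to $\ell^1$ norms on a pair of blocks costs at most $CN_p^d$. The weights are comparable on each pair of blocks. This gives $|X_p|_s\le C_sN_p^{\tau_2+d}\|R_p\|_s$. ∎

### 5.4 Proof of Theorems 1.2 and 1.3

By Lemmas 5.1 and 5.3, $T_p$ converges to a conjugation of $K$ with $\omega\cdot D+A_\infty$. Diagonalize the blocks of sign $+$ by unitary matrices, and those of sign $-$ by their $\mathcal C$-conjugates. This change of variables is symplectic. It is bounded on every $\mathcal H^r$, because the weights are comparable on each block. So $\omega$ is reducible.

Regime (A) gives Theorem 1.2. Regime (C), with $L=M\eta^{-1/k_*}$, gives the first part of Theorem 1.3. For constant $q$, use regime (B) with $\delta=k_*-1$ and $L=M\eta^{-1/\delta}$. When $L$ is not large, the measure estimates hold after increasing $C$. ∎

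## Appendix A. Chains of resonant sites

The argument follows [Bo, BB]. The difference is that $k_\alpha$ may drift along the chain.

**Lemma A.1.** *There is $C_1=C_1(\nu,d)$ with the following property, for large $\rho$. Assume (D), $B\ge\rho$ and $r\ge B^{2C_1}$. Let $\alpha_0,\dots,\alpha_n$ be sites with distinct modes and*
$$|j_i|\le2r,\qquad|\alpha_i-\alpha_{i-1}|\le B,\qquad|k_{\alpha_i}-k_{\alpha_{i-1}}|\le B/r .$$
*Then $n<B^{C_1}$.*

*Proof.* All exponents in this proof depend only on $\nu,d$.

First suppose that $nB\le r$ and that all signs are equal, say to $+$. Let $Q(t,y)=t^2-|y|^2$ on $\mathbb R^{1+d}$, and use the same letter for its bilinear form. Put
$$\xi_i=(\lambda_{j_i},j_i),\qquad y_i=(-\omega\cdot\ell_i,j_i),\qquad u_i=y_i-y_{i-1}.$$
Then $Q(\xi_i)=m$, $\xi_i-y_i=(k_{\alpha_i},0)$ and $|u_i|\le3B$. From $2Q(\xi_i,\xi_{i'}-\xi_i)=-Q(\xi_{i'}-\xi_i)$ and $|\xi_i|\le Cr$ we get
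$$|Q(\xi_i,u_{i'})|\le C(1+|i-i'|)^2B^2. \tag{A.1}$$

For an interval of indices $I\subset\{1,\dots,n\}$, let $F_I=\operatorname{span}\{u_i:i\in I\}$, and choose a basis among these $u_i$. Its $Q$-Gram matrix is an integer matrix plus a matrix of rank at most one that is quadratic in $\omega$. So its determinant is $P(\omega)$, where $P$ is an integer polynomial of degree at most $2$ with $|P|\le B^C$.

This polynomial is nonzero. If the spatial parts of the basis are independent, then $P(0)\ne0$. Otherwise $F_I$ contains $(1,0)$, so $Q$ is nondegenerate on $F_I$ and $P(\omega)\ne0$. By (D), Cramer's rule and (A.1), the $Q$-orthogonal projector $\pi_I$ onto $F_I$ satisfies
$$\|\pi_I\|\le B^C,\qquad|\pi_I\xi_i|\le B^C(\#I)^2\quad(i\in I).$$

We claim that there are exponents $c_k$ such that $\#I\ge B^{c_k}$ implies $\dim F_I\ge k$. We can take $c_1=0$. Suppose that $\dim F_I=k$ and $\#I\ge t:=\lceil B^{c_k}\rceil$. Every subinterval with $t$ elements then spans $F_I$. Hence $|\pi_I\xi_i|\le B^Ct^2$ for all $i\in I$. For $i,i'\in I$ it follows that
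$$|j_i-j_{i'}|\le|\pi_I(y_i-y_{i'})|\le2B^Ct^2+B^CnB/r\le3B^Ct^2 .$$
The $j_i$ are distinct, so $\#I\le(7B^Ct^2)^d$. This defines $c_{k+1}$ and proves the claim. Since $\dim F_I\le d+1$, we obtain $n<B^{c_*}$ with $c_*=c_{d+2}$.

For arbitrary signs, let $C_1=c_*(c_*+2)+3$ and suppose that $n=\lceil B^{C_1}\rceil$. A run of equal signs has at most $B^{c_*}+1$ sites. So the sites of either sign form a chain with $B'=B^{c_*+2}$ in place of $B$, and $nB'\le r$. This gives $n\le2(B')^{c_*}+2<B^{C_1}$, a contradiction. ∎

## Appendix B. Parametric resonance and proof of Theorem 1.4

Here $q=1$ and $\lambda_j=\sqrt{1+|j|^2}$. We use the notation of sites in every dimension.

**Lemma B.1.** *Let $v=\mathsf a\cos(\varphi_1+k\cdot x)$ with $k\in\{0,e_1\}$. Let $\lambda_j$ be large, $0<\mathsf a\le\lambda_j$, and $\lambda_{j+pk}\ge\lambda_j/2$ for all $p\in\mathbb Z$. If*
$$|\omega_1-\lambda_j-\lambda_{j+k}|\le g:=\frac{\mathsf a}{4\sqrt{\lambda_j\lambda_{j+k}}},$$
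*then (1.2) has an exponentially growing solution.*

*Proof.* The sites $(pe_1,\pm,j+pk)$, $p\in\mathbb Z$, span an invariant subspace of $K$, on which $\|V\|\le Cg$. On the two sites $(0,+,j)$ and $(e_1,-,j+k)$, the matrix of $K$ is
$$\begin{pmatrix}\zeta_0+e&g\\-g&\zeta_0-e\end{pmatrix},\qquad\zeta_0\in\mathbb R,\quad|e|\le g/2 .$$
If $|\zeta-\zeta_0|\le2g$, all other diagonal entries are at distance at least $\lambda_j$ from $\zeta$. The Schur complement of $K-\zeta$ onto the two sites thus has determinant
$$(\zeta-\zeta_0)^2+g^2-e^2+O(g^3/\lambda_j).$$
By Rouché's theorem it vanishes within $g/2$ of $\zeta_0+i\sqrt{g^2-e^2}$. So $K\psi=\zeta\psi$ for some $\psi\neq0$ with $\operatorname{Im}\zeta>0$. The three-term recurrence in $p$ shows that $\psi$ is smooth. The solution $e^{-i\zeta t}\psi(\omega t)$ grows exponentially. ∎

*Proof of Theorem 1.4.* The law of $\omega_1$ has density at least $c/M$ on $[M,7M/4]$. If $\nu\ge2$, the same holds on $[0,7M/4]$. For $k=0$, Lemma B.1 gives the unstable intervals
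$$\big||\omega_1|-2\lambda_j\big|\le \mathsf a/(4\lambda_j).$$

(1) These intervals are disjoint for $j\ge C\mathsf a$. Sum their lengths over $C\mathsf a\le j\le0.8M$ if $\nu\ge2$, and over $0.6M\le j\le0.8M$ if $\nu=1$.

(2) Distinct large values of $|j|^2$ give disjoint intervals. By Landau's theorem, at least $cM^2/\sqrt{\log M}$ of them lie in $[M,7M/4]$. Each has length at least $c/M$.

(3) By Legendre's theorem, every positive integer congruent to $1$ or $2$ modulo $4$ is a sum of three squares. So for large $|\omega_1|$ there is $j$ with $|\omega_1^2/4-\lambda_j^2|\le3/2$. Then $\big||\omega_1|-2\lambda_j\big|\le2/\lambda_j$. Thus every $\omega$ with $|\omega_1|\ge C$ is unstable.

(4) Let $\mathsf a=M^{-1}\log M$ and $\eta=\mathsf a/(4M)$. Consider the points $j=(h,y,0)\in\mathbb Z\times\mathbb Z^2\times\mathbb Z^{d-3}$ with
$$M/10\le h\le M/5,\qquad0.6M\le|y|\le0.8M .$$
There are at least $cM^3$ of them. By Lemma B.1, the interval of radius $\eta$ about $\xi_j=\lambda_j+\lambda_{j+e_1}$ is unstable. It lies in $[M,7M/4]$.

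We count the pairs of these intervals that intersect. A direct computation gives
$$\xi_j^2+\frac{(2h+1)^2}{\xi_j^2}=4(|y|^2+h^2+h)+6,$$
and the fraction lies in $(0,1)$. If $|\xi_j-\xi_{j'}|\le2\eta$, the two integers on the right must agree. The two fractions then differ by $O(\mathsf a)$. Hence
$$|h-h'|\le C\log M,\qquad|y|^2-|y'|^2=E:=(h'-h)(h'+h+1).$$

Fix $h,h'$. For $y\neq y'$ write $y-y'=tu$, with $t\geq1$ and $u$ primitive. Then $t\mid E$ and $|u|\le2M/t$. Given $t$ and $u$, the vector $y+y'$ lies on a line orthogonal to $u$, which leaves at most $CM/|u|$ choices. So the number of pairs $(y,y')$ is at most
$$CM^2\sum_{t\mid E,\ t\le2M}t^{-1}.$$
For $h=h'$ the sum is $O(\log M)$. For $h\ne h'$ it is at most $s(|h-h'|)\,s(h+h'+1)$, where $s(n)=\sum_{t\mid n}t^{-1}$. Since $\sum_{n\le X}s(n)\le2X$, there are at most $CM^3\log M$ intersecting pairs in all.

Apply the Cauchy–Schwarz inequality to the sum of the indicator functions of the intervals. Their union has length at least
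$$c\,\frac{(M^3\eta)^2}{\eta M^3\log M}\ge cM .\qquad∎$$

## References

[ADHH] D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, *A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems*, Comm. Math. Phys. 354 (2017).

[BBHM] P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).

[BLM] D. Bambusi, B. Langella, R. Montalto, *Growth of Sobolev norms for unbounded perturbations of the Schrödinger equation on flat tori*, arXiv:2012.02654.

[BB] M. Berti, P. Bolle, *Sobolev quasi-periodic solutions of multidimensional wave equations with a multiplicative potential*, Nonlinearity 25 (2012), 2579–2613.

[BFPT] M. Berti, R. Feola, M. Procesi, S. Terracina, *Reducibility of Klein–Gordon equations with maximal order perturbations*, arXiv:2402.11377.

[Bh] R. Bhatia, *Matrix Analysis*, Springer, 1997.

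[Bo] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Ann. of Math. Stud. 158, 2005.

[CW] W. Craig, C. E. Wayne, *Newton's method and periodic solutions of nonlinear wave equations*, Comm. Pure Appl. Math. 46 (1993).

[E1] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992), 447–482.

[E2] L. H. Eliasson, *Almost reducibility for the quasi-periodic linear wave equation*. The result is credited in [Mo] to Eliasson, Grébert and Kuksin.

[EK] L. H. Eliasson, S. Kuksin, *On reducibility of Schrödinger equations with quasiperiodic in time potentials*, Comm. Math. Phys. 286 (2009).

[F] L. Franzoi, *Reducibility for a linear wave equation with Sobolev smooth fast driven potential*, arXiv:2301.08009.

[FM] L. Franzoi, A. Maspero, *Reducibility for a fast driven linear Klein–Gordon equation*, arXiv:1806.01704.

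[La] E. Landau, *Über die Einteilung der positiven ganzen Zahlen in vier Klassen nach der Mindestzahl der zu ihrer additiven Zusammensetzung erforderlichen Quadrate*, Arch. Math. Phys. (3) 13 (1908).

[LAT] C. M. Le, R. Akashi, S. Tsuneyuki, *Defining a well-ordered Floquet basis by the average energy*, arXiv:2005.05631.

[MW] W. Magnus, S. Winkler, *Hill's Equation*, Interscience, 1966.

[Mo] R. Montalto, *A reducibility result for a class of linear wave equations on $\mathbb T^d$*, Int. Math. Res. Not., doi:10.1093/imrn/rnx167; arXiv:1702.06880.

[SB] P. M. Schindler, M. Bukov, *Geometric Floquet theory*, arXiv:2410.07029.

[SLX] Y. Sun, J. Li, B. Xie, *Reducibility for wave equations of finitely smooth potential with periodic boundary conditions*, arXiv:1802.08133.
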